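\documentclass[11pt,reqno]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amssymb,amsthm,amsmath,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Universal Number Fields for Lattice Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $n$ we construct one number field of degree $n$, with discriminant of polynomial bit length, whose ideal lattices are as hard as arbitrary lattices of rank $n$. The field is chosen before the input lattice, the ideals belong to its full ring of integers, and no hypothesis is assumed. More precisely:
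\begin{itemize}
\item For every $\gamma\ge 1$, the problems SVP, SIVP and CVP with approximation factor $(1+2^{-n})\gamma$ in rank $n$ reduce in deterministic polynomial time to the same problems with factor $\gamma$ on ideals of this field.
\item The field can be taken to be pure, or real multiquadratic when $n$ is a power of two. It is found by a zero-error algorithm in expected polynomial time.
\item A field whose ideals approximate all well-conditioned lattices to within a small constant must have root discriminant exponential in $n$.
\end{itemize}
\end{abstract}
\maketitle

\section{\bf Introduction}

\begin{definition}
Let $K$ be a number field of degree $n$, with ring of integers $\OO_K$ and discriminant $\Delta_K$. We give $K_\R=K\otimes\R$ the Euclidean norm
$$\|x\|^2=\frac1n\sum_{\sigma:K\to\C}|\sigma(x)|^2 .$$
An \emph{ideal} of $K$ is a nonzero fractional ideal of $\OO_K$, viewed as a lattice in $K_\R$.
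\end{definition}

The worst-case assumption behind ring-based lattice cryptography \cite{LM,PR,LPR} has the following form. One fixes a number field in each degree, and assumes that it is hard to find approximately shortest vectors in its ideals. The adversary may have preprocessed the field \cite{PR}, and the approximation factor is typically polynomial in $n$. It is natural to ask whether there is any choice of fields for which this assumption follows from the corresponding one for general lattices of the same rank.

Several results suggest that ideals are easier. Under heuristic assumptions, Cramer--Ducas--Wesolowski \cite{CDW} reach the factor $\exp(\tilde O(\sqrt n))$ in cyclotomic fields in quantum polynomial time, and Pellet-Mary--Hanrot--Stehl\'e \cite{PHS} improve on general lattice reduction after preprocessing a field of small discriminant. Bauch et al.\ \cite{BBVLV} recover short generators of principal ideals in multiquadratic fields by exploiting the many subfields.

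There has been recent progress on hardness. For ideals in power-of-two cyclotomic rings, Liu--Feng--Pan \cite{LFP} prove NP-hardness of exact CVP, and Feng--Liu--Luo--Pan \cite{FLLP} prove it for SVP in the coefficient $\ell_\infty$ norm. Wan \cite{WanCyc} proves it for Euclidean SVP on cyclic lattices. Such results start from NP-hard problems, so they are not expected to reach the factors used in cryptography: at factor $O(\sqrt n)$ the gap problems already lie in $\mathrm{NP}\cap\mathrm{coNP}$ \cite{AR}.

The work closest to ours is that of Martin \cite{Martin}. Given a lattice, he constructs in deterministic polynomial time a number ring of the same rank and an ideal of that ring which approximates the lattice, up to scaling and an orthogonal transformation. The ring is built from the input lattice, so this does not address any field fixed in advance. Also, the ring need not be a full ring of integers. When it is required to be one, his reduction succeeds conjecturally, in quantum polynomial time.

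In this paper we remove both restrictions, and so answer the question above affirmatively. There are three problems to solve.

The first is that a fixed field must offer exponentially many shapes, and we must be able to find the right one. Multiplication of ideals is commutative, so we look for a commutative group of motions that is large enough. The co-cyclic approximation of Paz--Schnorr \cite{PS} provides one: every well-conditioned lattice is close to a multiple of a shear of one fixed, very unbalanced lattice, and these shears form a group isomorphic to $\R^{n-1}$.

The second is to realize the shears by ideals. We use polynomially many small primes, with two prime ideals above each of them. Passing from one prime ideal to the other does not change the norm. We arrange that its effect is a prescribed shear, whatever has been chosen at the remaining primes. Each prime then controls one binary digit of one coordinate of the shear.

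The third is to find a field which has these local properties, has the right geometry at infinity, and has a known ring of integers. Fields generated by radicals have orthogonal bases, and for them all three requirements reduce to finding primes in prescribed progressions and intervals.

Section 2 contains the statements. Section 3 sets up the local data and defines framed fields. Section 4 approximates a lattice by an ideal of a framed field, and section 5 constructs such fields, which proves Theorem \ref{universal}. Theorems \ref{reduction} and \ref{lower} are proved in sections 6 and 7.

\section{\bf Main theorems}

The norm of a matrix is its operator norm. The \emph{distortion} of an injective linear map $f$ between Euclidean spaces is
$$\kappa(f)=\max_{\|x\|=1}\|f(x)\|\Big/\min_{\|x\|=1}\|f(x)\|.$$
It is submultiplicative, and we use it also for group isomorphisms between lattices.

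\begin{definition}
Identify $K_\R$ with $\R^n$ by an orthonormal basis. We say that $K$ is \emph{$s$-universal} if, for every $B\in GL_n(\R)$ with $\kappa(B)\le 2^s$, there are $c>0$ and $g\in GL_n(\R)$ such that
$$\|g-1\|\le 2^{-s}\qquad\text{and}\qquad c\,gB\,\Z^n\ \text{ is an ideal of }K.$$
\end{definition}

This does not depend on the orthonormal basis. Some bound on $\kappa(B)$ is necessary, since the ideals of one field, scaled to covolume one, lie in a compact set of lattices.

\begin{theorem}[Universal fields]\label{universal}
Let $s\ge n\ge 2$ be integers. There is an $s$-universal field $K=\Q(\sqrt[n]{D})$ of degree $n$ with $\OO_K=\Z[\sqrt[n]{D}]$ and
$$\log|\Delta_K|=O(n^5s^2).$$
If $n$ is a power of two, there is also a real multiquadratic $s$-universal field of degree $n$ satisfying this bound. In both cases:
\begin{enumerate}
\item a zero-error randomized algorithm finds such a field, an integral basis and some auxiliary data in expected time polynomial in $s$;
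\item given this output and a rational matrix $B$ with $\kappa(B)\le2^s$, a deterministic algorithm computes $c$ and the columns of $c\,gB$, as elements of $K$, in time polynomial in $s$ and the size of $B$.
\end{enumerate}
\end{theorem}

Let $L\subset\Q^d$ be a lattice of rank $n$, given by a basis, with successive minima $\lambda_i(L)$. With approximation factor $\gamma\ge1$, the problem SVP asks for a nonzero vector of $L$ of length at most $\gamma\lambda_1(L)$. The problem SIVP asks for $n$ independent vectors of $L$ of length at most $\gamma\lambda_n(L)$. The problem CVP asks, given $t\in\Q^d$, for a vector of $L$ within $\gamma\dist(t,L)$ of $t$. For an ideal, the basis and the target are given as elements of $K$. Denominators can be cleared, so it makes no difference whether ideals are required to be integral.

\begin{theorem}[Reduction to one field]\label{reduction}
For each $n\ge2$, fix a field $K_n$, with its auxiliary data, given by Theorem \ref{universal} with $s=9n$. Let $\gamma\ge 1$. Each of \textup{SVP}, \textup{SIVP} and \textup{CVP} with factor $(1+2^{-n})\gamma$ on arbitrary lattices of rank $n$ reduces to the same problem with factor $\gamma$ on ideals of $K_n$. The reduction runs in deterministic polynomial time and makes at most one oracle call.
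\end{theorem}

The field $K_n$ depends neither on the input, nor on its bit length, nor on $\gamma$. Thus an algorithm for ideals of $K_n$, even one that uses advice about the field, gives an algorithm for all lattices of rank $n$ with the same advice and polynomial overhead. For example, combining Theorem \ref{reduction} with the NP-hardness of SVP within every constant factor \cite{Khot,WanConst}, we see that constant-factor SVP on ideals of $K_n$ has no polynomial-size circuits unless $\mathrm{NP}\subset\mathrm{P}/\mathrm{poly}$.

Our fields have large discriminant. This cannot be avoided, even if orthogonal transformations and constant distortion are allowed.

\begin{theorem}[Discriminant bound]\label{lower}
Let $K$ have degree $n\ge 2$ and let $0<\epsilon\le 1/100$. Suppose that for every $B\in GL_n(\R)$ with $\kappa(B)\le2$ there is an isomorphism of distortion at most $e^\epsilon$ from $B\Z^n$ onto an ideal of $K$. Then
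$$|\Delta_K|^{1/n}\ \ge\ \frac{\sqrt\epsilon}{2n}\,(100\epsilon)^{-(n-1)/4}.$$
\end{theorem}

For large $n$ and $s\ge n$, it follows that every $s$-universal field has $\log|\Delta_K|\gg n^2s$. It also follows that cyclotomic fields of large degree do not satisfy the hypothesis with $\epsilon=1/200$. We make no claim about the hardness of their ideals.

\section{\bf Defining Framed Fields}

Fix $s\ge n\ge2$ and put
$$r=8s,\qquad m=2^{10rn},\qquad T=11rn,\qquad \J=\{1,\dots,n-1\}\times\{1,\dots,T\}.$$
Let $p_j$, for $j\in\J$, be the $|\J|$ smallest primes congruent to $1$ modulo $8n$. They have size $T^{O(1)}$. Indeed, take a prime $\ell$ between $8nT$ and $16nT$, and apply Linnik's theorem to the $\ell-1$ reduced classes modulo $8n\ell$ which are $1$ modulo $8n$.

Let $N_j$ be the least power of $p_j$ with $N_j\ge nT2^Tp_j$, and put
$$N=\prod_{j\in\J}N_j,\qquad Y=N/m .$$
Then $N\equiv1\pmod{8n}$, $Y>1$, and
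\begin{equation}\label{sizeN}
\log N=O(nT^2)=O(n^3s^2).
\end{equation}
Let $\Gamma\subset(\Z/N)^\times$ be the group of classes congruent to $1$ modulo every $p_j$. It has odd order, so squaring is an automorphism of $\Gamma$.

\begin{definition}
A \emph{twist} is a family of $n$-th roots of unity $\zeta_{j,i}\in\Z_{p_j}$, for $j\in\J$ and $1\le i\le n-1$, such that $\zeta_{j,i}\ne1$ whenever $i$ is the first coordinate of $j$.

Given a twist, classes $a_1,\dots,a_{n-1}$ modulo $N$, and $S\subset\J$, we define $a_i(S)\in\Z/N$ by
$$a_i(S)\equiv\zeta_{j,i}\,a_i \pmod{N_j}\quad(j\in S),\qquad a_i(S)\equiv a_i\pmod{N_j}\quad(j\notin S).$$
\end{definition}

\begin{lemma}\label{digits}
For any twist, one can compute $a_1,\dots,a_{n-1}\in\Gamma$ with the following property. Given $\xi\in\Q^{n-1}$, one can compute $S\subset\J$ and $b\in n\Z^{n-1}$ such that, for all $i$,
$$b_i\equiv-a_i(S)\pmod N,\qquad |b_i/N-\xi_i|\le n\,2^{1-T}.$$
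Both computations take deterministic polynomial time.
\end{lemma}

\begin{proof}
Put $\beta_i(S)=-n^{-1}a_i(S)\in\Z/N$. The Chinese remainder theorem gives
\begin{equation}\label{crt}
\frac{\beta_i(S)}N\equiv\frac{\beta_i(\emptyset)}N+\sum_{j\in S}\frac{d_{j,i}}{N_j}\pmod 1,
\end{equation}
where the $d_{j,i}$ are any integers with
$$d_{j,i}\equiv(1-\zeta_{j,i})\,a_i\,(nN/N_j)^{-1}\pmod{N_j}.$$
In particular $d_{j,i}$ does not depend on $S$.

For $j=(i',t)$ put $\delta_{j,i}=2^{-t}$ if $i=i'$, and $\delta_{j,i}=0$ otherwise. We choose $a_i$ modulo $N_j$ and $d_{j,i}$ so that
\begin{equation}\label{err}
|d_{j,i}/N_j-\delta_{j,i}|\le p_j/N_j\le 2^{-T}/(nT).
\end{equation}
If $\zeta_{j,i}=1$, then $\delta_{j,i}=0$, and we take $a_i\equiv1$ and $d_{j,i}=0$. If $\zeta_{j,i}\neq1$, then $1-\zeta_{j,i}$ is a unit because $p_j\nmid n$. As $a_i$ runs over the classes modulo $N_j$ which are $1$ modulo $p_j$, the admissible integers $d_{j,i}$ fill a residue class modulo $p_j$. We take a member of this class nearest to $N_j\delta_{j,i}$ and solve for $a_i$. These choices define $a_i\in\Gamma$.

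Now let $\xi$ be given. Put $(i,t)$ in $S$ when the $t$-th binary digit of the fractional part of $\xi_i/n-\beta_i(\emptyset)/N$ is $1$. By \eqref{crt} and \eqref{err}, the class $\beta_i(S)$ contains an integer $\beta_i$ with
$$|\beta_i/N-\xi_i/n|\le2^{-T}+|\J|\,2^{-T}/(nT)\le2^{1-T}.$$
Take $b_i=n\beta_i$.
\end{proof}

From now on, once a twist is chosen, the $a_i$ are those given by Lemma \ref{digits}. In sections 3--5 and the appendix, rows and columns are numbered $0,\dots,n-1$, and block matrices have diagonal blocks of sizes $1$ and $n-1$.

\begin{definition}
A \emph{framed field} is a number field $K$ of degree $n$, together with a twist, a $\Q$-basis $e_0=1,e_1,\dots,e_{n-1}$ and an invertible matrix $P=\left(\begin{smallmatrix}1&\pi\\0&P'\end{smallmatrix}\right)$, such that:
\begin{itemize}
\item[(F1)] The $e_i$ are orthogonal, and $2^{-n}Y\le\|e_i\|\le2^nY$ for $i\ge1$.
\item[(F2)] The matrix $nP$ is integral, $\|P\|\le n$, $\|P^{-1}\|\le n^2$, and
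$\fa=\{\sum x_ie_i: x\in P\Z^n\}$
is an ideal of $K$.
\item[(F3)] For each $j\in\J$ there are embeddings $\phi_j,\phi_j':K\to\Q_{p_j}$ such that, for $i\ge 1$,
$$\phi_j(e_i)\equiv a_i,\qquad \phi_j'(e_i)\equiv\zeta_{j,i}\,a_i\pmod{N_j\Z_{p_j}}.$$
\end{itemize}
\end{definition}

We identify $K_\R$ with $\R^n$ by the orthonormal basis $e_i/\|e_i\|$. The auxiliary data in Theorem \ref{universal} consist of the twist modulo the $N_j$, the $a_i$, the $e_i$, the matrix $P$, and rationals $\tilde y_i\in[2^{-n},2^n]$ such that
$$|y_i/\tilde y_i-1|\le2^{-r},\qquad\text{where } y_i=\|e_i\|/Y\quad(1\le i\le n-1).$$

\section{\bf Effective approximation of a lattice by an ideal}

For a row vector $\xi\in\R^{n-1}$, put
$$U(\xi)=\begin{pmatrix}m&m\xi\\0&I_{n-1}\end{pmatrix}.$$
The next lemma is a form of the approximation theorem of Paz--Schnorr \cite{PS}. We need the determinant $m$ to be fixed before the lattice is given, so we include a proof in the appendix.

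\begin{lemma}\label{shear}
Let $A\in GL_n(\R)$ satisfy $\kappa(A)\le2^r$. There are a rational $c>0$, a vector $\xi\in\Q^{n-1}$, and matrices $V\in GL_n(\Z)$ and $g\in GL_n(\R)$ such that
$$U(\xi)V=c\,gA,\qquad\|g-1\|\le2^{-r}.$$
If $A$ is rational, they can be computed in deterministic polynomial time.
\end{lemma}

\begin{lemma}\label{ideal}
Let $K$ be a framed field, let $S\subset\J$, and let $b\in n\Z^{n-1}$ satisfy $b_i\equiv-a_i(S)\pmod N$. Put $G=\left(\begin{smallmatrix}N&b\\0&I_{n-1}\end{smallmatrix}\right)$. Then $\{\sum x_ie_i:x\in GP\Z^n\}$ is an ideal of $K$.
\end{lemma}

\begin{proof}
Let $\fb$ be the set of $x\in\fa$ such that $\phi'_j(x)\in N_j\Z_{p_j}$ for $j\in S$ and $\phi_j(x)\in N_j\Z_{p_j}$ for $j\notin S$. These embeddings send $\OO_K$ into $\Z_{p_j}$, so $\fb$ is an ideal.

We use coordinates with respect to the $e_i$. Elements of $\fa$ have coordinates in $\frac1n\Z$, and $n$ is prime to $N$. By (F3), $\fb$ is the kernel of the map
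$$\fa\to\Z/N,\qquad x\mapsto x_0-\sum_{i\ge1}b_ix_i .$$
This map is onto because $e_0\in\fa$, so $\fb$ has index $N$ in $\fa$.

Since $n$ divides $N-1$ and every $b_i$, we have for $x\in\fa$
$$Gx-x=\Big((N-1)x_0+\sum_{i\ge1}b_ix_i\Big)e_0\in\Z e_0 .$$
Thus $Gx\in\fa$, and its image in $\Z/N$ is $Nx_0=0$. So $G\fa\subset\fb$. Both have index $N$ in $\fa$, and hence they are equal.
\end{proof}

\begin{proposition}\label{framed}
A framed field is $s$-universal, and part \textup{(2)} of Theorem \ref{universal} holds for it.
\end{proposition}

\begin{proof}
Put
$$E=\diag(1,y_1,\dots,y_{n-1})\begin{pmatrix}1&0\\0&P'\end{pmatrix},$$
and let $\tilde E$ be the rational matrix obtained by replacing each $y_i$ by $\tilde y_i$. The matrices $P'$ and $P'^{-1}$ are blocks of $P$ and $P^{-1}$. Therefore
$$\kappa(\tilde E)\le2^{2n}n^3\le2^{5n},\qquad\|E\tilde E^{-1}-1\|\le2^{-r}.$$

Let $\kappa(B)\le2^s$. Then $\kappa(\tilde E^{-1}B)\le2^r$, and Lemma \ref{shear} gives
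$$U(\xi)V=c_1g_1\tilde E^{-1}B,\qquad\|g_1-1\|\le2^{-r}.$$
Apply Lemma \ref{digits} to the vector $(\xi-\pi)P'^{-1}$ to obtain $S$ and $b$, and put $\xi'=\pi+(b/N)P'$. Then $\|\xi'-\xi\|\le2n^32^{-T}$. Hence
$$U(\xi')=g_2U(\xi),\qquad g_2=\begin{pmatrix}1&m(\xi'-\xi)\\0&I_{n-1}\end{pmatrix},\qquad\|g_2-1\|\le2n^32^{-rn}\le2^{-r}.$$

By Lemma \ref{ideal}, the columns of $GPV$ are the coordinates, with respect to the $e_i$, of a basis of an ideal. In orthonormal coordinates this basis is
\begin{align*}
\diag(1,Yy_1,\dots,Yy_{n-1})\,GPV&=Y\diag(1,y_1,\dots,y_{n-1})\,U(b/N)PV\\
&=YE\,U(\xi')V\\
&=Yc_1\,gB,
\end{align*}
where $g=(E\tilde E^{-1})(\tilde Eg_2g_1\tilde E^{-1})$. Since $\|g_2g_1-1\|\le3\cdot2^{-r}$, we get
$$\|g-1\|\le2^{-r}+(1+2^{-r})\cdot2^{5n}\cdot3\cdot2^{-r}\le2^{5n+2-r}\le2^{-s}.$$
When $B$ is rational, $c=Yc_1$ and $GPV$ have been computed in deterministic polynomial time.
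\end{proof}

\section{\bf Constructing Framed Fields}

\subsection{Finding the ramified primes}
We need primes in progressions whose modulus is exponentially large. An exceptional zero could make primes too rare to sample in a given progression. The common multiplier $\eta$ below lets us avoid such progressions.

\begin{lemma}\label{primes}
There is an absolute integer constant $C\ge1$ with the following property. Let $h\ge1$ be a power of two, let $c_1,\dots,c_k$ be squares in $(\Z/N)^\times$, and let $x_1,\dots,x_k\ge(khN)^C$ be rationals. A zero-error algorithm finds, in expected polynomial time, a class $\eta\in(\Z/N)^\times$ and distinct primes $q_1,\dots,q_k$ with
$$x_i<q_i\le2x_i,\qquad q_i\equiv\eta c_i\pmod N,\qquad q_i\equiv1\pmod h .$$
\end{lemma}

\begin{proof}
We use the following consequence of \cite[Theorem 1.1]{TZ}. For each modulus $M\ge2$ there is at most one exceptional character $\chi$. It is real and nonprincipal, and its $L$-function has a zero in $(0,1)$. If $C$ is large enough, $x\ge M^C$, $(a,M)=1$, and either $\chi$ does not exist or $\chi(a)=-1$, then
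\begin{equation}\label{pnt}
\sum_{\substack{x<p\le2x\\ p\equiv a\ (\mathrm{mod}\ M)}}\log p\ \ge\ \frac{x}{2\varphi(M)}.
\end{equation}

Take $M=hN$. If $\chi$ exists, write $\chi=\chi_h\chi_N$ with factors modulo $h$ and $N$. Then $\chi_N$ is nonprincipal. Otherwise $\chi$ would have conductor $4$ or $8$, and the three primitive $L$-functions of these conductors are positive on $(0,1)$, as one sees by summing their series one period at a time.

Choose $\eta$ uniformly in $(\Z/N)^\times$. Since the $c_i$ are squares, $\chi$ takes the value $\chi_N(\eta)$ on all $k$ progressions. So with probability at least $1/2$, the bound \eqref{pnt} applies to all of them. In that case the $i$-th progression has at most $2x_i/M$ members in $(x_i,2x_i]$, and at least $x_i/(2M\log 2x_i)\ge2k$ of them are prime. A random member is then a prime not yet used with probability at least $1/(8\log2x_i)$.

We draw $O(k\log x_i)$ members for each $i$ and test them for primality \cite{AKS}. If some $i$ yields no new prime, we start again with a new $\eta$. Each round succeeds with probability at least $1/4$.
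\end{proof}

\subsection{Pure fields}
Choose a primitive $n$-th root of unity $\zeta_j\in\Z_{p_j}$ for each $j$, and use the twist $\zeta_{j,i}=\zeta_j^i$. Put $a_0=a_n=1$. Let $\rho$ be the product of the primes dividing $n$. As $p_j\equiv1\pmod{8n}$, quadratic reciprocity shows that $\rho$ is a square modulo each $p_j$, and hence modulo $N$.

Put $X=nY(nN)^C$. Apply Lemma \ref{primes} with $k=n$, $h=1$, and
\begin{gather*}
c_1=\rho^{-1}a_0/a_1,\qquad c_i=a_{i-1}/a_i\quad(2\le i\le n),\\
x_1=X/(\rho Y),\qquad x_i=X\quad(1<i<n),\qquad x_n=XY.
\end{gather*}
Set $w_1=\rho q_1$ and $w_i=q_i$ for $i\ge2$, so that
\begin{equation}\label{wcong}
w_i\equiv\eta\,a_{i-1}/a_i\pmod N\qquad(1\le i\le n).
\end{equation}
Define
$$D=w_1\cdots w_n,\qquad\theta=\sqrt[n]D>0,\qquad K=\Q(\theta),\qquad e_i=\frac{\theta^i}{w_1\cdots w_i},\qquad P=I_n.$$

The integer $D$ is squarefree and divisible by $\rho$. So $x^n-D$ is Eisenstein at every prime dividing its discriminant $\pm n^nD^{n-1}$. Hence $K$ has degree $n$ and $\OO_K=\Z[\theta]$. By \eqref{sizeN},
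$$\log|\Delta_K|=O(n^2\log N)=O(n^5s^2).$$

\emph{Condition \textup{(F1)}.} The conjugates of $e_i$ are $\omega^ie_i$, where $\omega^n=1$. So the $e_i$ are orthogonal and $\|e_i\|=e_i$. Write $q_i=u_ix_i$ with $1<u_i\le2$, and let $u$ be the geometric mean of the $u_i$. Then $\theta=uX$, and for $1\le i\le n-1$ we have
$$e_i/Y=u^i/(u_1\cdots u_i)\in[2^{-n},2^n].$$

\emph{Condition \textup{(F2)}.} We have $\theta e_{i-1}=w_ie_i$ for $1\le i\le n$, where $e_n=1=e_0$. So $\bigoplus_{i<n}\Z e_i$ is stable under $\Z[\theta]=\OO_K$.

\emph{Condition \textup{(F3)}.} By \eqref{wcong}, $D\equiv\eta^n\pmod N$. Hensel's lemma gives $\theta_j\in\Z_{p_j}$ with $\theta_j^n=D$ and $\theta_j\equiv\eta\pmod{N_j}$. Define $\phi_j(\theta)=\theta_j$ and $\phi'_j(\theta)=\zeta_j\theta_j$. Since $w_1\cdots w_i\equiv\eta^i/a_i$, we get $\phi_j(e_i)\equiv a_i$ and $\phi'_j(e_i)\equiv\zeta_j^ia_i$.

Thus $K$ is a framed field.

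\subsection{Real multiquadratic fields}
Let $n=2^k$. Identify $\{0,\dots,n-1\}$ with $\F_2^k$ by binary expansion, and write $v\cdot i$ for the standard pairing. For $j=(i',t)$ choose $u_j\in\F_2^k$ with $u_j\cdot i'=1$, and use the twist $\zeta_{j,i}=(-1)^{u_j\cdot i}$.

Since $\Gamma$ has odd order, we may raise its elements to exponents in $\Z[1/2]$. For $v\ne0$ put
$$z_v=\prod_{i\ne0}a_i^{-(2/n)(-1)^{v\cdot i}}\in\Gamma .$$
For nonzero $i,i'$, the sum of $(-1)^{v\cdot i'}$ over the $v$ with $v\cdot i=1$ is $-n/2$ if $i=i'$, and is $0$ otherwise. Therefore
\begin{equation}\label{hadamard}
\prod_{v\cdot i=1}z_v=a_i\qquad(i\ne0).
\end{equation}

Put $X=(16n^2N)^C$, and let $Z$ be the power of two with $Y^{4/n}\le Z<2Y^{4/n}$. Lemma \ref{primes}, with $h=8n$, gives $2(n-1)$ distinct primes $q_v,q'_v$, indexed by $v\ne0$ and all congruent to $1$ modulo $8n$, such that
$$q_v\in(XZ,2XZ],\qquad q_v'\in(X,2X],\qquad q_v\equiv\eta z_v^2,\quad q_v'\equiv\eta\pmod N .$$
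Define
$$w_v=\frac{q_v}{q_v'},\qquad e_i=\prod_{v\cdot i=1}\sqrt{w_v},\qquad K=\sum_i\Q e_i,\qquad P=\begin{pmatrix}1&1/2\\0&1/2\end{pmatrix}^{\otimes k}.$$

With indices added in $\F_2^k$, we have $e_ie_{i'}=e_{i+i'}\prod_{v\cdot i=v\cdot i'=1}w_v$. Also $e_i$ is irrational for $i\ne0$. So $K$ is a real multiquadratic field of degree $n$, with automorphisms $\sigma_u(e_i)=(-1)^{u\cdot i}e_i$. By the multiplication rule, any choice of square roots of the $w_v$ in $\Q_p$ defines an embedding $K\to\Q_p$.

\emph{Condition \textup{(F1)}.} The $e_i$ are orthogonal and $\|e_i\|=e_i$. Each $w_v$ lies between $Y^{4/n}/2$ and $4Y^{4/n}$. For $i\ne0$ the product defining $e_i$ has $n/2$ factors, so $2^{-n/4}Y\le e_i\le2^{n/2}Y$.

\emph{Condition \textup{(F2)}.} The matrix $P$ has the required block form, and $nP$ is integral. Its $2\times2$ factor has norm at most $2$, and the inverse of that factor has norm at most $4$. This gives the two norm bounds.

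Normalize each valuation $\nu$ of $K$ above a prime $\ell$ by $\nu(\ell)=1$. Let $\fa'$ be the ideal defined by the conditions $\nu(x)\ge-1/2$ above the primes $q'_v$, and $\nu(x)\ge0$ above all other primes. We check, one prime at a time, that $\fa'=P\Z^n$ in the basis $e_i$.

Let $\ell$ be odd. The ideal $\fa'$ is Galois stable and $n$ is a unit in $\Z_\ell$. So $\fa'\otimes\Z_\ell$ is the direct sum of its intersections with the eigenspaces $\Q_\ell e_i$. Now $\nu(e_i)\in\{0,-1/2\}$ if $\ell$ is one of the $q_v'$, and $\nu(e_i)\in\{0,1/2\}$ otherwise. In each case the intersection is $\Z_\ell e_i$. This is as required, since $P\in GL_n(\Z_\ell)$.

Let $\ell=2$. Each $w_v$ has a square root in $1+4n\Z_2$. This gives an embedding $\psi:K\to\Q_2$ with $\psi(e_i)\in1+4n\Z_2$, and the $\psi\sigma_u$ are all the embeddings. Put $\mathcal H=((-1)^{u\cdot i})_{u,i}$ and $\Theta=\diag(\psi(e_i))$. Then
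$$\fa'\otimes\Z_2=\Theta^{-1}\mathcal H^{-1}\Z_2^n .$$
Since $\mathcal H^{-1}=\mathcal H/n$, the lattice $\mathcal H^{-1}\Z_2^n$ lies between $\Z_2^n$ and $\frac1n\Z_2^n$. As $\Theta\equiv I_n\pmod n$, this lattice is stable under $\Theta^{\pm1}$. Finally, $\mathcal HP=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)^{\otimes k}$ is unimodular, so $\mathcal H^{-1}\Z_2^n=P\Z_2^n$.

\emph{Condition \textup{(F3)}.} Since $w_v\equiv z_v^2\pmod{N_j}$, there is a square root of $w_v$ in $\Z_{p_j}$ congruent to $z_v$ modulo $N_j$. These square roots define $\phi_j$, and $\phi_j(e_i)\equiv a_i$ by \eqref{hadamard}. Take $\phi_j'=\phi_j\sigma_{u_j}$.

Thus $K$ is a framed field. Put $d_i=\prod_{v\cdot i=1}q_vq'_v$. The argument for (F2), with $\sqrt{d_i}$ in place of $e_i$, shows that $\OO_K$ is $P\Z^n$ in the basis $\sqrt{d_i}$. This gives an integral basis. Since $(\det P)^2=n^{-n}$, it also gives $\Delta_K=\prod_id_i$, and so $\log\Delta_K=O(n^2\log N)=O(n^5s^2)$.

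\medskip
In both constructions the only randomized step is Lemma \ref{primes}. Each $\|e_i\|$ is a real root of a known rational number, so the $\tilde y_i$ can be computed in polynomial time. Together with Proposition \ref{framed}, this proves Theorem \ref{universal}.

\section{\bf Lattice problems in a fixed field}

We prove Theorem \ref{reduction}. An arbitrary lattice need not have a basis of distortion $2^{O(n)}$, so we first rescale the directions which are much too short or much too long to matter. For CVP we may replace the target by its projection to the span of $L$, and we work in this span.

\subsection{Rescaling}
Let $b_1,\dots,b_n$ be an LLL-reduced basis of $L$ \cite{LLL}, with Gram--Schmidt vectors $b_i^*$. Then $\|b_i^*\|\le2^{n/2}\|b_k^*\|$ for $i\le k$. The matrix $\mu$ expressing the $b_i$ in terms of the $b^*_i$ is unitriangular, with off-diagonal entries in $[-1/2,1/2]$.

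We will use the following bounds, here and in the appendix. If $\mu$ is any $n\times n$ unitriangular matrix with entries in $[-1,1]$, then
\begin{equation}\label{unitri}
\|\mu\|\le n,\qquad\|\mu^{-1}\|\le2^{n-1}.
\end{equation}
Indeed, by induction, an entry of $\mu^{-1}$ at distance $k\ge1$ from the diagonal has absolute value at most $2^{k-1}$. So all its absolute row and column sums are at most $2^{n-1}$.

Let $R>0$ be a rational number, to be chosen for each problem. Let $u$ be the largest index with $\|b_u^*\|<2^{-5n}R$, or $0$ if there is none. Let $v$ be the least index with $\|b_v^*\|>2^{2n}R$, or $n+1$ if there is none. Then $\|b_i^*\|<2^{-4n}R$ for $i\le u$, and $\|b_i^*\|>2^nR$ for $i\ge v$. In particular $u<v$.

Put $\tau_i=1$ for $u<i<v$, and choose powers of two $\tau_i$ such that
$$2^{-4n}R\le\tau_i\|b_i^*\|<2^{1-4n}R\quad(i\le u),\qquad 2^nR<\tau_i\|b_i^*\|\le2^{n+1}R\quad(i\ge v).$$
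Let $L'$ be the image of $L$ under the linear map $b_i^*\mapsto\tau_ib_i^*$. In the orthonormal basis $b_i^*/\|b_i^*\|$, it has basis matrix $\diag(\tau_i\|b_i^*\|)\,\mu$, whose diagonal entries lie in $[2^{-5n}R,2^{2n}R]$.

Replace the numbers $\tau_i\|b_i^*\|$ by rationals in the same interval, with relative error at most $2^{-9n}$. By \eqref{unitri}, the resulting rational matrix has distortion at most $2^{7n}\cdot n2^{n-1}\le2^{9n}$. Theorem \ref{universal} now gives an explicit isomorphism from $L'$ onto an ideal of $K_n$, of distortion at most
$$\Big(\frac{1+2^{-9n}}{1-2^{-9n}}\Big)^2\le1+2^{-2n}.$$
It carries rational targets to elements of $K_n$. So one oracle call solves the given problem on $L'$ with factor $(1+2^{-2n})\gamma$. As $(1+2^{-2n})^2\le1+2^{-n}$, it is enough to pass from $L'$ to $L$ with a further loss of at most $1+2^{-2n}$.

Let $W$ be the span of $b_1,\dots,b_{v-1}$. Let $\Psi$ be the linear map which multiplies $b_i^*$ by $\tau_i$ for $i\le u$ and fixes the other $b_i^*$. Put $\delta=2^{-3n}R$. The choice of the $\tau_i$ gives the following.
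\begin{itemize}
\item[(i)] Every vector of $L$ or $L'$ outside $W$ has length greater than $4R$.
\item[(ii)] $\Psi$ maps $L\cap W$ onto $L'\cap W$, and $\Psi^{-1}$ does not increase lengths.
\item[(iii)] Call $x$ \emph{reduced} if its coefficients on $b_1^*,\dots,b_u^*$ lie in $[-1/2,1/2]$. Every $x$ can be made reduced by subtracting an integer combination of $b_1,\dots,b_u$, and the result $\bar x$ satisfies $\|\Psi\bar x\|\le\|x\|+\sqrt n\,2^{-4n}R\le\|x\|+\delta$.
\end{itemize}

\subsection{The three problems}

\emph{SVP.} Choose $R$ with $\|b_1\|\le R\le2\|b_1\|$. Then $u=0$, so $\Psi$ is the identity. By (i) and (ii), $L$ and $L'$ have the same vectors of length at most $R$, and hence the same first minimum. We output the vector found in $L'$ if it is shorter than $b_1$, and $b_1$ otherwise.

\emph{SIVP.} Choose $R$ between $\max_i\|b_i^*\|$ and twice that number. Then $v=n+1$, $L'=\Psi L$, and
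$$\lambda_n(L)\ge\|b_n^*\|\ge2^{-n}R.$$
Take $n$ independent vectors of $L$ of length at most $\lambda_n(L)$, reduce them, and adjoin $b_1,\dots,b_u$. This set still has rank $n$. By (iii), and because $\|\Psi b_i\|\le2\delta$ for $i\le u$, we obtain
$$\lambda_n(L')\le\lambda_n(L)+\delta\le(1+2^{-2n})\lambda_n(L).$$
We apply $\Psi^{-1}$ to the vectors found in $L'$. By (ii) they are short enough.

\emph{CVP.} Put $d_0=\dist(t,L)$. By Babai's algorithm \cite{Babai}, after translating $t$ by a lattice vector we may assume that $t$ is reduced and $\|t\|\le2^{n/2}d_0$. If $t=0$ we are done. Otherwise choose $R$ with $\|t\|\le R\le2\|t\|$, so that $d_0\ge2^{-n}R$.

A vector $x\in L$ closest to $t$ has length at most $2R$, so it lies in $W$. Applying (iii) to $x-t$, and then (ii), gives
$$\dist(\Psi t,L')\le d_0+\delta\le(1+2^{-2n})d_0 .$$
We solve CVP on $L'$ with target $\Psi t$, and obtain $x'\in L'$ with $\|x'-\Psi t\|\le(1+2^{-n})\gamma d_0$.

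If $\|x'-\Psi t\|\ge\|t\|$, then $0$ is a valid answer. Otherwise $\|x'\|<\|t\|+\|\Psi t\|\le2R+\delta$, so $x'\in W$. By (ii), $\Psi^{-1}x'$ lies in $L$ and is within $\|x'-\Psi t\|$ of $t$, so it is a valid answer.

\medskip
This completes the proof of Theorem \ref{reduction}.

\begin{remark}
The exact problems are also preserved if the field may depend on the bit length of the input. After clearing denominators, squared lengths and distances are integers, and both the optimum and the distortion of the basis are at most $2^{\mathrm{poly}}$. One omits the rescaling and applies Theorem \ref{universal} with $s$ a large enough polynomial in the bit length.
\end{remark}

\section{\bf A lower bound for the discriminant of a universal field}

We prove Theorem \ref{lower} by comparing the number of shapes of ideals with the number of shapes of lattices. Write $\Delta=|\Delta_K|$.

For each ideal $\fb$, use Minkowski's theorem to choose a nonzero $x\in\fb$ with
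$$\max_\sigma|\sigma(x)|^n\le\Delta^{1/2}\Nm\fb .$$
Then $\fc=x\fb^{-1}$ is an integral ideal of norm at most $\Delta^{1/2}$. The numbers
$$\ell_\sigma=\log\big(\max_{\sigma'}|\sigma'(x)|\big/|\sigma(x)|\big)$$
are nonnegative, and their sum is at most $\frac12\log\Delta$ because $|\Nm x|\ge\Nm\fb$. Define the \emph{type} of $\fb$ to be $\fc$ together with the integers $\lfloor\ell_\sigma/\epsilon\rfloor$. If $\fb$ and $\fb'$ have the same type, then multiplication by $x'/x$ is an isomorphism $\fb\to\fb'$ of distortion at most $e^{2\epsilon}$.

The number of possible $\fc$ is at most $\Delta\,\zeta_K(2)\le2^n\Delta$. Each $\lfloor\ell_\sigma/\epsilon\rfloor$ takes at most $\epsilon^{-1}(1+\log\Delta)\le\epsilon^{-1}n\Delta^{1/n}$ values. So the number of types is at most
\begin{equation}\label{types}
(2n/\epsilon)^n\Delta^2 .
\end{equation}

Let $\mathcal B$ be the ball $\|F\|\le1/10$ in the space of real symmetric $n\times n$ matrices with zero diagonal. This space has dimension $n(n-1)/2$. For $F\in\mathcal B$ put $Q_F(y)=y^{\top}(1+F)y$. This form takes the value $1$ at the signed unit vectors, and is at least $1.8$ at all other nonzero vectors of $\Z^n$. The lattice $(\Z^n,Q_F)$ has a basis of distortion less than $2$. So by hypothesis we can attach an ideal, and hence a type, to each $F$.

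Suppose $F$ and $F'$ have the same type. Composing three isomorphisms, of total distortion at most $e^{4\epsilon}$, gives $V\in GL_n(\Z)$ and $c>0$ with
$$c\,Q_F\le Q_{F'}\circ V\le e^{8\epsilon}c\,Q_F .$$
Comparing minima gives $c\le1\le e^{8\epsilon}c$. Since $\epsilon\le1/100$, it follows that
$$|Q_{F'}(Vy)-Q_F(y)|\le(e^{8\epsilon}-1)Q_F(y)\le10\epsilon\|y\|^2\qquad(y\in\R^n).$$
Thus $V$ is a signed permutation matrix, and $\|V^\top F'V-F\|\le10\epsilon$.

The matrices of any one type are therefore covered by $2^nn!\le(2n)^n$ balls of radius $10\epsilon$. Comparing volumes and using \eqref{types}, we get
$$(100\epsilon)^{-n(n-1)/2}\le(4n^2/\epsilon)^n\Delta^2 .$$
Taking $2n$-th roots proves Theorem \ref{lower}.

\appendix
\section{\bf Approximation by the matrices $U(\xi)$}

\begin{proof}[Proof of Lemma \ref{shear}]
Put $\delta=2^{-3r-1}$. Since $r\ge n\ge2$, we have $2n\delta\le2^{-2r-1}$.

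Choose a power of two $c_0$ such that, for $A_1=c_0A$, the Frobenius norm of $A_1^{-1}$ lies in $(\delta,2\delta]$. Then
$$\|A_1^{-1}\|\le2\delta,\qquad\|A_1\|\le2^r\sqrt n/\delta\le2^{5r}.$$
Round each entry of $A_1$ to a nearest integer. This gives an integer matrix $A_2=g_1A_1$ with $\|g_1-1\|\le n\delta$ and $1\le|\det A_2|\le2^{6rn}$.

Let $H=A_2V_1$, with $V_1\in GL_n(\Z)$, be the Hermite normal form. Thus $H$ is upper triangular and $0\le H_{ik}<H_{ii}$ for $k>i$. Dividing each row by its diagonal entry and using \eqref{unitri}, we get $\|H^{-1}\|\le2^{n-1}$.

Let $t$ be the least positive integer with $t^n\det H\ge m$. Since $m=2^{10rn}$, we have $t\ge2^{4r}$. Let $J$ be the matrix with ones in the positions $(i,i-1)$ and zeros elsewhere, and put
$$M=tH+J=g_2\,tH,\qquad g_2=1+t^{-1}JH^{-1}.$$
Then $\|g_2-1\|\le2^{n-1-4r}\le\delta$.

The minimality of $t$ gives $(1-\delta)^n\le m/(t^n\det H)\le1$. Also $(1-\delta)^n\le\det g_2\le(1+\delta)^n$. Hence $|m/\det M-1|\le2n\delta$. So the matrix
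$$g_3=\diag(m/\det M,1,\dots,1)$$
satisfies $\|g_3-1\|\le2n\delta$.

The submatrix of $M$ with rows $1,\dots,n-1$ and columns $0,\dots,n-2$ is unitriangular. Replace row $0$ of $M$ by $(0,\dots,0,\pm1)$, choosing the sign so that the resulting integer matrix $V_2$ has determinant $1$. Then $g_3MV_2^{-1}$ is rational, has determinant $m$, and agrees with the identity in rows $1,\dots,n-1$. So it equals $U(\xi)$ for some $\xi\in\Q^{n-1}$. Therefore
$$U(\xi)\,V_2V_1^{-1}=tc_0\,g_3g_2g_1A,\qquad\|g_3g_2g_1-1\|\le(1+2^{-2r-1})^3-1\le2^{-r}.$$
For rational $A$ every step takes polynomial time, including the computation of $H$ and $V_1$ \cite{KB}.
\end{proof}

\end{document}
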